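\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{cor}[subsubsection]{Corollary}

\newcommand{\sL}{\mathscr{L}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\sfA}{\mathsf{A}}
\newcommand{\sfE}{\mathsf{E}}
\newcommand{\sfG}{\mathsf{G}}
\newcommand{\sfJ}{\mathsf{J}}
\newcommand{\sfL}{\mathsf{L}}
\newcommand{\sfU}{\mathsf{U}}
\newcommand{\sfW}{\mathsf{W}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\tG}{\widetilde{G}}
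\newcommand{\half}{\tfrac12}
\newcommand{\off}{\mathrm{off}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\inn}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ad}{Ad}

\title[Theta correspondences in odd residual characteristic]{Local theta correspondences between supercuspidal representations in odd residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(G,G')$ be a type I dual pair over a non-archimedean local field of odd residual characteristic $p$. We determine the theta correspondence between all supercuspidal representations of $\tG$ and $\tG'$, including the wildly ramified ones, in terms of cuspidal types. Two such representations correspond if and only if they have data which are related by the moment maps and by a theta correspondence over the residue field. Descriptions of this kind were known for large $p$, by work of Loke--Ma--Savin and of Loke--Ma.
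\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $k$ be a non-archimedean local field whose residual characteristic $p$ is odd. There is no other condition on $k$ or on $p$. We normalize the valuation by $\nu(k^\times)=\mathbb{Z}$, and we fix an additive character $\psi$ of $k$ whose conductor is the maximal ideal.

Representations are smooth and complex. A representation is \emph{supercuspidal} if its matrix coefficients have compact support (modulo $\bC^\times$ on a covering group). Thus the split group $\mathrm{O}_2(k)$ has no supercuspidal representations. A \emph{$p$-element} of a profinite group is an element of a pro-$p$ subgroup, and a \emph{$p'$-element} is an element of finite order prime to $p$.

\subsection{}
Let $D$ be $k$, a quadratic extension of $k$, or the quaternion division algebra over $k$, with its standard involution. Let $V$ and $V'$ be right $D$-vector spaces with non-degenerate $\epsilon$-Hermitian and $(-\epsilon)$-Hermitian forms, and let $G$ and $G'$ be their full isometry groups. Notation introduced for $V$ is used for $V'$ with a prime.

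Put $W=\Hom_D(V,V')$. We write $x^\star$ for the adjoint of $x\in W$, so that $\inn{xv}{v'}_{V'}=\inn{v}{x^\star v'}_V$. We write $X^*$ for the adjoint of $X\in\End_D(V)$, and $\Tr X\in k$ for its reduced trace down to $k$. The symplectic form on $W$, the action of $\GL(V)\times\GL(V')$ and the moment maps are
\[
\inn{x}{y}=\Tr(x^\star y),\qquad (g,g')x=g'xg^{-1},\qquad M(x)=x^\star x,\qquad M'(x)=xx^\star .
\]
Let $\tG$ and $\tG'$ be the preimages of $G$ and $G'$ in the $\bC^\times$-cover $\Mp(W)$ of $\Sp(W)$. We denote by $\theta$ the theta correspondence attached to $\psi$.

\subsection{}\label{sec:data}
We use the cuspidal types of Stevens \cite{St08} and Skodlerack \cite{Sk3}, which are modelled on those of Bushnell--Kutzko \cite{BK}. They are recalled in Section~\ref{sec:SC}. A \emph{supercuspidal datum} for $G$ is a tuple $\Sigma=(\sL,\beta,\hat\phi,\rho)$ as follows.
\begin{enumerate}[(SD1)]
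\item $(\sL,\beta)$ is a skew semisimple stratum. Here $\sL$ is a self-dual lattice function in $V$, and $\beta=-\beta^*$ generates a product of fields.
\item $\hat\phi$ is a semisimple character of the subgroup $\hat H\subseteq\GL(V)$ attached to $(\sL,\beta)$. It is invariant under $\iota(g)=(g^*)^{-1}$.
\item Let $G_\beta$ be the centralizer of $\beta$, and let $\sfG$ be the finite reductive quotient of the stabilizer $G_{\beta,\sL}$ of $\sL$ in $G_\beta$. No factor of $\sfG$ is a general linear group or a split $\mathrm{O}_2$, and $\rho$ is an irreducible cuspidal representation of $\sfG$.
\end{enumerate}
We have $V=V_0\oplus V_+$ and $V_+=\bigoplus_{r>0}V_r$, where $V_0=\ker\beta$ and $\beta$ has valuation $-r$ on $V_r$. Accordingly $\sfG=\sfG_+\times\sfG_0$ and $\rho=\rho_+\boxtimes\rho_0$. Let $\hat\phi_r$ be the restriction of $\hat\phi$ to $\hat H_r=\hat H\cap\GL(V_r)$.

The datum defines a compact open subgroup $J$ of $G$ and a canonical representation $\kappa$ of $J$. A pair of self-dual lattice functions $(\sL,\sL')$ defines a splitting of $\tG$ over $J$ (Section~\ref{sec:LM}), and
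\[
\pi_\Sigma=\ind_{J\times\bC^\times}^{\tG}\big((\kappa\otimes\rho)\boxtimes\mathrm{id}_{\bC^\times}\big)
\]
is irreducible and supercuspidal. When data $\Sigma$ and $\Sigma'$ are both given, $\pi_\Sigma$ and $\pi'_{\Sigma'}$ are formed with the splitting defined by their two lattice functions.

\subsection{}
We say that $\Sigma$ and $\Sigma'$ satisfy \emph{Condition} (M) if there is a $w\in W$ with the following properties.
\begin{enumerate}[(M1)]
\item $w$ vanishes on $V_0$ and maps $V_+$ isomorphically onto $V'_+$. Moreover $\beta=M(w)$ and $\beta'=-M'(w)$.
\item $w(\sL_t\cap V_r)=\sL'_{t-r/2}\cap V'_r$ for all $r>0$ and all $t$.
\item $\hat\phi'_r(wgw^{-1})=\hat\phi_r(g)^{-1}$ for all $r>0$ and $g\in\hat H_r$.
\item Under the isomorphism $\sfG_+\cong\sfG'_+$ induced by $w$, the representation $\rho'_+$ is the contragredient of $\rho_+$. Moreover $\rho_0\boxtimes\rho'_0$ occurs in the Weil representation of the finite symplectic space $\sfW_{00}$.
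\end{enumerate}
Here $\sfW_{00}$ is the graded piece of degree zero of the lattice function on $\Hom_D(V_0,V'_0)$ defined by $\sL$ and $\sL'$.

\begin{thm}\label{thm:main}
Let $p$ be odd and let $(G,G')$ be any irreducible type I dual pair.
\begin{enumerate}[(i)]
\item If $\Sigma$ and $\Sigma'$ satisfy Condition (M), then $\theta(\pi_\Sigma)=\pi'_{\Sigma'}$.
\item Conversely, let $\pi$ and $\pi'$ be irreducible supercuspidal representations of $\tG$ and $\tG'$ with $\theta(\pi)=\pi'$. Then $\pi=\pi_\Sigma$ and $\pi'=\pi'_{\Sigma'}$ for some data $\Sigma$ and $\Sigma'$ satisfying Condition (M).
\end{enumerate}
\end{thm}

Theorem~\ref{thm:first} gives the first occurrence of every supercuspidal representation in every Witt tower. We also obtain an exhaustion theorem for the non-split cover.

\begin{cor}\label{cor:Mp}
For odd $p$, every irreducible genuine supercuspidal representation of a metaplectic group is of the form $\pi_\Sigma$.
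\end{cor}

\subsection{}
Loke, Ma and Savin \cite{LMS} described the correspondence between epipelagic representations when $p$ is large compared with the rank. Depth zero is due to Pan \cite{Pan02}, who also treated some representations of positive depth \cite{Pan19}. The strongest earlier result known to us is that of Loke and Ma \cite{LM}. It is stated in terms of Yu's data, for $k$ of characteristic zero and $p$ large enough for Kim's exhaustion theorem. In a remark after their main theorem they ask for a version in terms of the types of Bushnell--Kutzko and Stevens. Theorem~\ref{thm:main} is such a version. It includes the wildly ramified representations, which exist for small $p$ and have no Yu datum. The shape of Condition (M), the decomposition by depth and the use of the generalized lattice model are taken from \cite{LM}. A description of a different nature, by Langlands parameters, was given by Atobe and Gan \cite{AG}.

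In the wild case $\hat\phi$ does not factor along a tower of twisted Levi subgroups, and we do not attempt to compute with it in the oscillator representation. We pass instead to the pair $(\GL(V),\GL(V'))$ acting on $C_c^\infty(W)$. There the multiplicity of a semisimple character can be read off from its intertwining. The Fourier transform of $W$ normalizes this action and induces $\iota$. We show that a multiplicity in the oscillator representation equals the trace of the Fourier transform on the corresponding multiplicity space for the general linear groups. That space turns out to be a line. The argument combines the Weyl transform, familiar from the character theory of the Weil representation \cite{Ho,Th}, with Glauberman's correspondence, whose use for classical groups is due to Stevens \cite{St01}.

The case $p=2$ is not treated. The cuspidal types that we use are not available there.

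\section{Supercuspidal representations}\label{sec:SC}

This section recalls the theory of semisimple characters. For commutative $D$, the facts (S1)--(S4) below are in \cite[\S3]{St05} and \cite[\S\S3--4]{St08}. For quaternionic $D$ they are in \cite{Sk1,Sk2,Sk3}. We take $\psi(\half\,\cdot)$ as the additive character in these references. A hat marks an object attached to $\GL(V)$.

\subsection{Semisimple strata}
Lattice functions are as in \cite[\S4]{LMS}, and we assume that their jumps are rational. They are then the lattice sequences of the references, up to a change of index. We write $\sL_{t+}=\bigcup_{u>t}\sL_u$, and we use the same convention for other filtrations. Put
\[
\fa_t=\{X\in\End_D(V) : X\sL_u\subseteq\sL_{u+t}\text{ for all }u\}.
\]
We call $(\sL,\beta)$ \emph{semisimple} if the corresponding stratum $[\Lambda,n,0,\beta]$ is semisimple in the sense of \cite[Definition~3.2]{St05}. It is then a direct sum of simple strata, on which $\beta$ has negative valuation, and at most one stratum on which $\beta=0$. It is \emph{skew} if $\sL$ is self-dual, $\beta^*=-\beta$ and this sum is orthogonal.

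Let $V_r$ be the sum of the simple summands on which $\beta$ has valuation $-r$. Then $\sL$ is split by $V=\bigoplus_{r\ge0}V_r$, and
\[
\beta(\sL_t\cap V_r)=\sL_{t-r}\cap V_r\qquad(r>0).
\]
A direct sum of semisimple strata with distinct values of $r$ is semisimple. We write $X_{rs}\in\Hom_D(V_s,V_r)$ for the blocks of $X\in\End_D(V)$. Let $B$ be the centralizer of $\beta$ in $\End_D(V)$, and put $\fb_t=\fa_t\cap B$.

\subsection{Semisimple characters}
A semisimple stratum defines lattices $\fb_{0+}\subseteq\fh\subseteq\fj\subseteq\fa_{0+}$, groups
\[
\hat H=1+\fh,\qquad \hat J^1=1+\fj,\qquad \hat J=\fb_0^\times\hat J^1,
\]
and a set of \emph{semisimple characters} $\hat\phi$ of $\hat H$. The group $\hat\sfG=\hat J/\hat J^1=\fb_0^\times/(1+\fb_{0+})$ is a product of general linear groups over finite fields.

\begin{enumerate}[(S1)]
\item The lattices $\fh$ and $\fj$ are $\fb_0$-bimodules, and $\fj^2+p\fj\subseteq\fh$. They and the semisimple characters are unchanged when $\sL$ is translated. Replacing $\beta$ by $-\beta$ preserves the lattices and inverts the characters. If $\beta=0$, then $\fh=\fj=\fa_{0+}$ and $\hat\phi=1$. If $V=V_r$ with $r>0$, then $\fa_{r/2}\subseteq\fj$, $\fa_{r/2+}\subseteq\fh$ and
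\[
\hat\phi(1+X)=\psi(\half\Tr\beta X)\qquad(X\in\fa_{r/2+}).
\]
\item The intertwining set of $\hat\phi$ in $\GL(V)$ is $\hat J^1B^\times\hat J^1$. The objects $\fh$, $\fj$, $\hat\phi$ are normalized by $\hat J$ and by every element of $B^\times$ which normalizes $\sL$. The form $\hat\phi([g,h])$ is non-degenerate on $\hat J^1/\hat H\cong\fj/\fh$. Hence a unique irreducible representation $\hat\eta$ of $\hat J^1$ contains $\hat\phi$, and it has dimension $[\fj:\fh]^{1/2}$.
\item Suppose that the stratum is skew. Then $\iota$ preserves $\hat H$, $\hat J^1$, $\hat J$ and the set of semisimple characters. Let $H$, $J^1$, $J$ be the intersections of these groups with $G$, so that $J/J^1=\sfG$. Suppose that $\hat\phi$ is $\iota$-invariant and put $\phi=\hat\phi|_H$. The form $\phi([g,h])$ is non-degenerate on
\[
\sfJ:=J^1/H\cong\{X\in\fj/\fh:X^*=-X\},
\]
and a unique irreducible representation $\eta$ of $J^1$ contains $\phi$. The intertwining set of $\eta$ in $G$ is $J^1G_\beta J^1$, and the non-zero intertwining spaces have dimension one.
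\end{enumerate}

The next lemma is proved in Appendix~\ref{app:blocks}.

\begin{lemma}\label{lem:blocks}
\begin{enumerate}[(i)]
\item The lattices $\fh$ and $\fj$ are the direct sums of their blocks. Their $(r,r)$ blocks are the lattices $\fh_r$ and $\fj_r$ attached to the stratum on $V_r$. If $r\ne s$ and $m=\max(r,s)$, their $(r,s)$ blocks are those of $\fa_{m/2+}$ and $\fa_{m/2}$ respectively.
\item The semisimple characters of $\hat H$ are exactly the functions
\[
1+X\mapsto\prod_{r>0}\hat\phi_r(1+X_{rr}),
\]
where each $\hat\phi_r$ is a semisimple character of $\hat H_r=1+\fh_r$.
\end{enumerate}
\end{lemma}

\subsection{Beta-extensions}\label{sec:beta}
Let $\iota$ be an involution of a pro-$p$ group $\hat Q$ with fixed group $Q$, and let $\hat\tau$ be an $\iota$-stable irreducible representation of $\hat Q$. By Glauberman's theorem \cite[Theorem~13.6]{Is}, there are an irreducible representation $\tau$ of $Q$ and an operator $I$ such that
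\begin{equation}\label{eq:Gl}
I^2=1,\qquad I\hat\tau(g)I=\hat\tau(\iota g)\ \ (g\in\hat Q),\qquad \tr(\hat\tau(h)I)=\tr\tau(h)\ \ (h\in Q).
\end{equation}
We call $\tau$ the Glauberman correspondent of $\hat\tau$.

Let $\Sigma$ be a supercuspidal datum. Choose a minimal $\iota$-stable parabolic subgroup of $\hat\sfG$, and let $\hat U\subseteq\fb_0^\times$ be the preimage of its unipotent radical. Then $U=\hat U\cap G$ is a pro-$p$ Sylow subgroup of $G_{\beta,\sL}$.

\begin{enumerate}[(S1)]\setcounter{enumi}{3}
\item The representation $\hat\eta$ has a distinguished extension $\hat\eta_U$ to $\hat U\hat J^1$, which is $\iota$-stable and is intertwined by $B^\times$. Its Glauberman correspondent $\eta_U$ is an extension of $\eta$ to $UJ^1$, and is intertwined by $G_\beta$. There are extensions of $\eta_U$ to $J$. They do not depend on $U$, and are called \emph{$\beta$-extensions}.
\end{enumerate}

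The $\beta$-extensions are the twists of any one of them by the characters of $\sfG$ of order prime to $p$. Since $\dim\eta$ is a power of $p$, exactly one has a determinant of $p$-power order. We denote it by $\kappa$. This is the $p$-primary $\beta$-extension of \cite{BHS}.

\subsection{Exhaustion}
The condition on $\sfG$ in (SD3) says that $G_\beta$ has compact centre and that $\sL$ is a vertex of its building. We call $\rho$ cuspidal if its restriction to the identity component $\sfG^\circ$ is cuspidal.

\begin{thm}[\cite{St08}, \cite{MS}, \cite{Sk3}]\label{thm:exh}
Every irreducible supercuspidal representation $\pi$ of $G$ contains $\kappa\otimes\rho$ for some supercuspidal datum.
\end{thm}

For orthogonal groups the references treat $\mathrm{SO}(V)$. Applied to the restriction of $\pi$, they give $(\sL,\beta,\hat\phi)$ such that the $\sfG$-module $\Hom_{J^1}(\kappa,\pi)$ contains a cuspidal representation of $\sfG^\circ$. This is the statement above.

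\section{Lattice model and covering groups}

\subsection{Finite Weil representations}
Write $\sgn$ for the quadratic character of $\bF_p^\times$. Determinants of operators on finite modules are taken over $\bF_p$. Let $z$ be a $p'$-element acting on an $\bF_p$-space $\sfU$, with fixed space $\sfU^z$. If $\sfU_z=(z-1)\sfU$ has even dimension $2n$, we put
\[
\varepsilon_\sfU(z)=\sgn\big((-1)^n\det(z-1\,|\,\sfU_z)\big).
\]
This sign is multiplicative in direct sums. For the sum of a module and its dual,
\begin{equation}\label{eq:hyp}
\varepsilon_{\sfU\oplus\sfU^\vee}(z)=\sgn\det(z\,|\,\sfU).
\end{equation}

Now let $\sfU$ be symplectic, and let $\omega_\sfU$ be G\'erardin's Weil representation of $\Sp(\sfU)$. We use the following facts \cite{Ge,Ho,Th}.
\begin{enumerate}[(W1)]
\item Orthogonal sums give tensor products.
\item If $g$ stabilizes a Lagrangian $\sfL$, it acts on the $\sfL$-fixed line by $\sgn\det(g\,|\,\sfL)$.
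\item $\tr\omega_\sfU(g)\neq0$ for all $g$.
\item If $z$ is a $p'$-element, then $\det\omega_\sfU(z)=1$ and $\tr\omega_\sfU(z)=\varepsilon_\sfU(z)|\sfU^z|^{1/2}$.
\end{enumerate}

\begin{lemma}\label{lem:trk}
If $z\in J$ is a $p'$-element, then $\tr\kappa(z)=\varepsilon_\sfJ(z)|\sfJ^z|^{1/2}$.
\end{lemma}

\begin{proof}
Pushing out $J^1$ along $\phi$ gives a central extension of $\sfJ$ by $\bC^\times$. Since $p$ is odd, it can be identified with the standard Heisenberg group of $\sfJ$. The identifications form a torsor under the $p$-group $\Hom(\sfJ,\bC^\times)$, so $z$ fixes one of them. Hence $\kappa(z)=c\,\omega_\sfJ(z)$, where $c$ is a root of unity of order prime to $p$. Both operators have determinant one and $\dim\kappa$ is a power of $p$. So $c=1$.
\end{proof}

\subsection{Generalized lattice model}\label{sec:LM}
Let $(R,\sS)$ be the irreducible representation of the Heisenberg group of $W$, with
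\[
R(x)R(y)=\psi(\half\inn xy)R(x+y).
\]
For a lattice $N\subseteq W$, let $N^\perp$ be its dual under $\psi(\inn{\cdot}{\cdot})$. The lattice function
\[
\sB_t=\{x\in W: x\sL_u\subseteq\sL'_{u+t}\text{ for all }u\}
\]
satisfies $\sB_t^\perp=\sB_{(-t)+}$ \cite[\S6.2]{LMS}. Put $\sfW=\sB_0/\sB_{0+}$. For a lattice $N\supseteq\sB_0$ and a coset $\Omega=w+N$, define
\[
\sS_\Omega=\{v\in\sS: R(y)v=\psi(\inn yw)v\text{ for all }y\in N^\perp\}.
\]
Then $\sS$ is the direct sum of the finite-dimensional spaces $\sS_\Omega$ with $\Omega\in W/N$.

The space $\sS_{\sB_0}$ is the Heisenberg representation of $\sfW$. Each $g$ in the stabilizer of $\sB$ has a unique lift $\omega(g)\in\Mp(W)$ which acts on $\sS_{\sB_0}$ through $\omega_\sfW$. This is the \emph{splitting defined by $(\sL,\sL')$}, as in \cite{LM}. It is compatible with orthogonal sums by (W1), and $\omega(g)\sS_\Omega=\sS_{g\Omega}$ if $gN=N$.

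A pro-$p$ subgroup $Q$ of the stabilizer fixes a Lagrangian of $\sfW$, and hence a self-dual lattice $A$ between $\sB_{0+}$ and $\sB_0$. By (W2), $\omega(Q)$ fixes the $A$-fixed vector $v_A$. So $\omega|_Q$ is the usual lattice model splitting, and it takes values in the double cover of $\Sp(W)$ \cite[Chapter~2, II]{MVW}. As $p$ is odd, $Q$ has only one splitting into the double cover. In particular \emph{the splitting over a pro-$p$ subgroup is independent of $\sB$ and is compatible with conjugation}.

\subsection{Supercuspidal representations of covering groups}

\begin{prop}\label{prop:cover}
\begin{enumerate}[(i)]
\item The representation $\pi_\Sigma$ is irreducible and supercuspidal.
\item Suppose that $\tG$ splits over $G$. Then, for any choice of $\sL'$, every irreducible genuine supercuspidal representation of $\tG$ is of the form $\pi_\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
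(i) We follow \cite[\S5.3]{BK} and \cite[\S6]{St08}. Only pro-$p$ subgroups are involved, so the cover plays no role. It suffices to show that any $g$ which intertwines $\kappa\otimes\rho$ lies in $J$. By (S3) we may assume $g\in G_\beta$. The intertwining operator is then $\Phi\otimes a$, where $\Phi$ spans the intertwining space of $\eta$ and $a\in\End(\rho)$.

Suppose $g\sL\ne\sL$, and let $Q=G_{\beta,\sL}\cap g(1+\fb_{0+})g^{-1}$. Since $\sL$ is a vertex, the image of $Q$ in $\sfG$ is the unipotent radical of a proper parabolic subgroup of $\sfG^\circ$. Choose $U\supseteq Q$. By (S4) and the one-dimensionality in (S3), $\Phi$ also intertwines $\eta_U$. It follows that $a\rho(u)=a$ for all $u\in Q$. Since $\rho$ is cuspidal, $a=0$.

(ii) Let $c$ be the character of $\Mp(W)$ whose kernel is the double cover. It is the square map on $\bC^\times$. If $j\colon G\to\tG$ is a splitting, then $c\circ j$ has finite order, and its $p$-part is the square of a character. After twisting $j$ we may therefore assume that $c\circ j$ has order prime to $p$. Then $j=\omega$ on pro-$p$ subgroups. On any group $J$, the two splittings differ by a character of $\sfG$ trivial on $p$-elements. Such a twist preserves cuspidality, so (ii) follows from Theorem~\ref{thm:exh} and (i).
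\end{proof}

\subsection{A trace identity}
The group $\GL(W)$ acts on $C_c^\infty(W)$ by $(gf)(x)=f(g^{-1}x)$. Define
\[
\sF f(y)=\int_W f(x)\psi(\half\inn xy)\,dx,
\]
where self-dual lattices have volume one. Then $\sF^2=1$. The adjoint of $(g,g')\in\GL(V)\times\GL(V')$ for the symplectic form is $(g^*,g'^*)$. Hence
\begin{equation}\label{eq:FgF}
\sF g\sF=\iota(g)
\end{equation}
for every $g$ in a compact subgroup of $\GL(V)\times\GL(V')$, where $\iota$ acts on both factors.

For $\Omega=w+N$ as above, let $\hat\sS_\Omega$ be the space of functions $f$ supported on $\Omega$ with
\begin{equation}\label{eq:hatS}
f(x+y)=\psi(\half\inn wy)f(x)\qquad(y\in N^\perp).
\end{equation}
Equivalently, $f$ and $\sF f$ are both supported on $\Omega$. So $\sF$ preserves $\hat\sS_\Omega$.

\begin{prop}\label{prop:trace}
Let $g\in\Sp(W)$ be a $p$-element which stabilizes $\sB$, $N$ and $\Omega$. Then
\[
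\tr(g\sF\,|\,\hat\sS_\Omega)=\tr(\omega(g)\,|\,\sS_\Omega).
\]
\end{prop}

\begin{proof}
Take a $g$-stable $A$ and the vector $v_A$ as in Section~\ref{sec:LM}. Define $\Pi$ by $\Pi R(u)v_A=R(-u)v_A$. Then $\Pi=\int_WR(x)\,dx$, where on each vector the integral stabilizes over large lattices. Indeed, both sides fix $v_A$, and both intertwine $R(y)$ with $R(-y)$. Put $R(f)=\int f(x)R(x)\,dx$. Then
\[
R(gf)=\omega(g)R(f)\omega(g)^{-1},\qquad R(\sF f)=R(f)\Pi .
\]

Let $f\in\hat\sS_\Omega$ and $v\in\sS_N$. By \eqref{eq:hatS}, the function $x\mapsto f(x)R(x)v$ is constant on cosets of $N^\perp$. By the Stone--von Neumann theorem for $N/N^\perp$, the operators $R(x)$, with $x$ running over representatives of $\Omega/N^\perp$, form a basis of $\Hom(\sS_N,\sS_\Omega)$. So $f\mapsto R(f)$ identifies $\hat\sS_\Omega$ with $\Hom(\sS_N,\sS_\Omega)$. It turns $g\sF$ into $T\mapsto\omega(g)T\Pi\omega(g)^{-1}$, which has trace
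\[
\tr(\omega(g)\,|\,\sS_\Omega)\cdot\tr(\Pi\omega(g)^{-1}\,|\,\sS_N).
\]
The space $\sS_N$ is the sum of the lines $\bC R(u)v_A$ with $u\in N/A$. The operator $\Pi\omega(g)^{-1}$ permutes them by $u\mapsto-g^{-1}u$. Since $1+g$ is invertible on the $p$-group $N/A$, only $\bC v_A$ is preserved. As $v_A$ is fixed, the second factor is $1$.
\end{proof}

\section{Moment maps}

\subsection{Lifting the data}\label{sec:lift}
Let $(\sL,\beta,\hat\phi)$ be part of a supercuspidal datum for $G$. Let $V'_+$ be the space $V_+$ with the $(-\epsilon)$-Hermitian form $\inn{v_1}{\beta v_2}_V$. Let $V'_0$ be any $(-\epsilon)$-Hermitian space with a self-dual lattice function, and put $V'=V'_+\perp V'_0$. Let $w$ be the identity on $V_+$ and zero on $V_0$. Then $M(w)=\beta$. We define $\beta'$ by (M1), $\sL'\cap V'_+$ by (M2), and $\hat\phi'_r$ by (M3).

The function $\sL'$ is self-dual, because $\beta$ shifts $\sL\cap V_r$ by $-r$. On each $V'_r$ with $r>0$, the stratum $(\sL',\beta')$ is a translate of $(\sL,-\beta)$. So it is skew semisimple, and $\hat\phi'_r$ is a semisimple character by (S1). On $V'_r$ the adjoint is
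\begin{equation}\label{eq:adj}
X\mapsto\beta^{-1}X^*\beta .
\end{equation}
Since $\beta|_{V_r}$ normalizes $\hat\phi_r$, the character $\hat\phi'_r$ is invariant under the new involution. By Lemma~\ref{lem:blocks}, the $\hat\phi'_r$ define an $\iota$-invariant semisimple character $\hat\phi'$. The two adjoints agree on $B$, so $\sfG'_+=\sfG_+$.

Every pair satisfying (M1)--(M3) arises in this way, up to isometry. Condition (M) is symmetric in $\Sigma$ and $\Sigma'$: the map $x\mapsto x^\star$ is a symplectic isomorphism from $W$ to $\Hom_D(V',V)$, and we may replace $w$ by $w^\star$.

\subsection{A neighbourhood of $w$}
From now until the end of Section~\ref{sec:proof1}, $\Sigma$ and $\Sigma'$ are data satisfying (M1)--(M3). The spaces $W_{rs}=\Hom_D(V_s,V'_r)$ are mutually orthogonal, and they split $\sB$. So $\sfW=\bigoplus\sfW_{rs}$. Put $\sfW_\off=\bigoplus_{r\neq s}\sfW_{rs}$. We have $w=\sum_{r>0}w_r$ with $w_r\in\sB_{-r/2}\cap W_{rr}$.

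Define a lattice $N\supseteq\sB_0$ by its blocks, and set $\Omega=w+N$:
\[
\begin{array}{c|c|c}
\text{block} & N & N^\perp\\ \hline
(r,r)\text{ with }r>0 & \sB_{(-r/2)+} & \sB_{r/2}\\
\text{all others} & \sB_0 & \sB_{0+}
\end{array}
\]

\begin{lemma}\label{lem:est}
Let $x\in\Omega\cup N$ and $X\in\fj$.
\begin{enumerate}[(i)]
\item We have $xX\in N$, and $(xX)_{00}\in\sB_{0+}$.
\item If $x\in N\cap W_{00}$, then $xX\in N^\perp$ and $\inn w{xX}=0$.
\item If $X\in\fh$ and $X_{rr}\in\fa_{r+}$ for all $r>0$, then $xX\in N^\perp$ and $\psi(\half\inn w{xX})=1$.
\end{enumerate}
The same statements hold for $X'x$ with $X'\in\fj'$.
\end{lemma}

\begin{proof}
We have $x_{rr}\in\sB_{-r/2}$, and $x_{rs}\in\sB_0$ for $s\ne r$. Expand $(xX)_{rs}=\sum_u x_{ru}X_{us}$ and use Lemma~\ref{lem:blocks}.

The terms with $u\neq r$ lie in $\sB_{0+}$. The term $x_{rr}X_{rs}$ lies in $\sB_0$ if $s\ne r$, and in $\sB_{(-r/2)+}$ if $s=r$. This gives (i). In (ii), $xX$ has only blocks $(0,s)$, and they lie in $\sB_{0+}$.

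In (iii), the terms $x_{rr}X_{rs}$ with $s\neq r$ lie in $\sB_{0+}$. Every term of $(xX)_{rr}$ lies in $\sB_{r/2+}$, which is dual to $\sB_{-r/2}\ni w_r$. The proof for $X'x$ is the same.
\end{proof}

Define
\[
\hat K^1=\hat J^1\times\hat J'^1,\qquad \hat C=\{(b,b')\in\fb_0^\times\times\fb_0'^\times: b'w=wb\},\qquad \hat K=\hat C\hat K^1 .
\]
These groups are $\iota$-stable. Let $K^1$, $C$ and $K$ be their intersections with $G\times G'$. Then $K=CK^1$ and
\[
\hat K/\hat K^1=\hat\sfG_+\times\hat\sfG_0\times\hat\sfG'_0,\qquad K/K^1=\sfG_+\times\sfG_0\times\sfG'_0 .
\]
By Lemma~\ref{lem:est}(i), $\hat J\times\hat J'$ preserves $N$, and $\hat K$ preserves $\Omega$. Hence $K$ acts on $\sS_\Omega$. By \eqref{eq:FgF}, $\hat K$ acts on $\hat\sS_\Omega$.

\section{Theta correspondences I}\label{sec:I}

\subsection{}
Let $\omega_0$ be the Weil representation of $\sfW_{00}$. We regard it as a representation of $K/K^1$ on which $\sfG_+$ acts trivially. The aim of this section is the following result.

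\begin{prop}\label{prop:key}
The subspace of $\sS_\Omega$ on which $H\times H'$ acts by $\phi\boxtimes\phi'$ is isomorphic, as a $K$-module, to $(\kappa\boxtimes\kappa')\otimes\omega_0$.
\end{prop}

We first separate the block $W_{00}$. Write $W=W_{00}\perp W^\flat$. Then
\begin{equation}\label{eq:tensor}
\sS_\Omega=\omega_0\otimes\sT,\qquad \hat\sS_\Omega=\bC[\sfW_{00}]\otimes\hat\sT,\qquad \sF=\sF_0\otimes\sF^\flat,
\end{equation}
where $\sT$ and $\hat\sT$ are the spaces attached to the coset $\Omega\cap W^\flat$ in $W^\flat$. The groups $C$ and $\hat C$ preserve both summands of $W$, so they act factor by factor.

The group $K^1$ acts only on the second factor. Indeed, by Lemma~\ref{lem:est}(ii) it commutes on $\sS_\Omega$ with the operators $R(y)$ for $y\in N\cap W_{00}$, and these act irreducibly on the first factor.

The group $\hat K^1$ also acts only on the second factor. To see this, let $f=f_0\otimes f^\flat$, let $x=x_0+x^\flat\in\Omega$, and let $X\in\fj$. Parts (i) and (ii) of Lemma~\ref{lem:est} give
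\[
f(x(1+X))=f_0(x_0)\,f^\flat\big((x^\flat(1+X))^\flat\big).
\]
The same argument applies to $\hat J'^1$.

Thus \eqref{eq:tensor} makes $\sT$ a $K$-module and $\hat\sT$ a $\hat K$-module, and $\sF^\flat g\sF^\flat=\iota(g)$ on $\hat\sT$. Apply Proposition~\ref{prop:trace} to $W$, and to $W_{00}$ with the coset $\sB_0\cap W_{00}$. By (W3) we may divide the two identities, and we get
\begin{equation}\label{eq:trT}
\tr(g\sF^\flat\,|\,\hat\sT)=\tr(g\,|\,\sT)\qquad\text{for every $p$-element }g\in K.
\end{equation}

\subsection{The general linear groups}

\begin{lemma}\label{lem:GL}
The space $\Hom_{\hat K^1}(\hat\eta\boxtimes\hat\eta',\hat\sT)$ has dimension one.
\end{lemma}

\begin{proof}
We must show that the $\hat\phi\boxtimes\hat\phi'$-eigenspace of $\hat\sT$ has dimension $\dim\hat\eta\cdot\dim\hat\eta'$.

The elements $1+X$ with $X$ as in Lemma~\ref{lem:est}(iii) form a subgroup of $\hat H$. It acts trivially on $\hat\sS_\Omega$, and $\hat\phi$ is trivial on it. Together with $\prod_{r>0}\hat H_r$ it generates $\hat H$. The same holds for $\hat H'$. So it is enough to consider the group $\prod_{r>0}\hat H_r\times\hat H'_r$. We have
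\[
\hat\sT=\bC[\sfW_\off]\otimes\bigotimes_{r>0}\hat\sS_r,
\]
where $\hat\sS_r$ is attached to the coset $\Omega\cap W_{rr}$. The group acts factor by factor, and trivially on $\bC[\sfW_\off]$.

Fix $r>0$ and work on $V_r$. Then $\Omega\cap W_{rr}=w_r(1+\fa_{0+})$ and $N^\perp\cap W_{rr}=w_r\fa_r$. Putting $F(u)=f(w_ru)$ identifies $\hat\sS_r$ with the functions on $1+\fa_{0+}$ such that
\begin{equation}\label{eq:F}
F(u+Y)=\psi(\half\Tr\beta Y)F(u)\qquad(Y\in\fa_r).
\end{equation}
By (M3), the eigenvectors are the functions $F\in\hat\sS_r$ with
\[
F(h_1uh_2)=\hat\phi_r(h_1)\hat\phi_r(h_2)F(u)\qquad(h_1,h_2\in\hat H_r).
\]
By (S1), this condition already implies \eqref{eq:F}. It forces $F$ to be supported on elements which intertwine $\hat\phi_r$. By (S2), these form the set
\[
\hat J^1_rB^\times\hat J^1_r\cap(1+\fa_{0+})=\hat J^1_r .
\]
Since $\hat J^1_r$ normalizes $\hat\phi_r$, every coset of $\hat H_r$ in $\hat J^1_r$ supports such a function. So the eigenspace in $\hat\sS_r$ has dimension $[\fj_r:\fh_r]$.

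For $r>s$, Lemma~\ref{lem:blocks} shows that $X\mapsto w_rX$ and $X'\mapsto X'w_r$ give $C$-equivariant isomorphisms
\begin{equation}\label{eq:off}
(\fj/\fh)_{rs}\cong\sfW_{rs},\qquad (\fj'/\fh')_{sr}\cong\sfW_{sr}.
\end{equation}
The adjoint exchanges the $(r,s)$ and $(s,r)$ blocks of $\fj/\fh$, and likewise those of $\fj'/\fh'$. Therefore
\[
\dim\hat\eta\cdot\dim\hat\eta'=[\fj:\fh]^{1/2}[\fj':\fh']^{1/2}=|\sfW_\off|\prod_{r>0}[\fj_r:\fh_r].
\]
This is the dimension of the eigenspace.
\end{proof}

Choose $\hat U$ and $\hat U'$ as in Section~\ref{sec:beta}, so that they correspond under $w$ on $V_+$. Put
\[
\hat P=\hat K\cap(\hat U\hat J^1\times\hat U'\hat J'^1),\qquad \hat\tau=\hat\eta_U\boxtimes\hat\eta'_{U'}.
\]
Then $P=\hat P\cap K$ is a pro-$p$ Sylow subgroup of $K$.

\begin{lemma}\label{lem:GLP}
The space $\Hom_{\hat P}(\hat\tau,\hat\sT)$ has dimension one.
\end{lemma}

\begin{proof}
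The group $\hat P/\hat K^1$ acts on the line of Lemma~\ref{lem:GL} by a character $\xi$. This group is the unipotent radical of a parabolic subgroup of $\hat K/\hat K^1$, which is a product of general linear groups. The preimage of the parabolic subgroup in $\hat C$ acts on $\hat\sT$, and it normalizes $\hat\tau$ by (S4). So it fixes $\xi$. Each root subgroup is inverted by a diagonal matrix with entries $\pm1$. Hence $\xi^2=1$, and $\xi=1$ because $p$ is odd.
\end{proof}

\subsection{Descent}
We need an elementary fact.

\begin{lemma}\label{lem:avg}
Let a $p'$-element $z$ act on a finite $p$-group $Q$, with fixed group $Q^z$. Let $f$ be a function on the coset $Qz\subseteq Q\rtimes\langle z\rangle$ which is invariant under conjugation by $Q$. Then $f$ has the same average over $Qz$ as over $Q^zz$.
\end{lemma}

\begin{proof}
The $p'$-part of an element of $Qz$ lies in $Qz$, and it is $Q$-conjugate to $z$ by the Schur--Zassenhaus theorem. So $Qz$ is the disjoint union of $[Q:Q^z]$ conjugates of $Q^zz$.
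\end{proof}

\begin{lemma}\label{lem:line}
The space $\Hom_{K^1}(\kappa\boxtimes\kappa',\sT)$ is a line. The character $\chi$ by which $K/K^1$ acts on it is trivial on $p$-elements.
\end{lemma}

\begin{proof}
Let $\hat Q$ be $\hat K^1$ or $\hat P$, and let $Q$ be its group of $\iota$-fixed points. By \eqref{eq:Gl} and (S4), there is an involution $I$ on the space of $\hat\tau$ which realizes $\iota$ and satisfies $\tr(\hat\tau(h)I)=\tr(\kappa\boxtimes\kappa')(h)$ for $h\in P$. The map $T\mapsto\sF^\flat TI$ is an involution of $\Hom_{\hat Q}(\hat\tau,\hat\sT)$. This space is a line by Lemmas~\ref{lem:GL} and~\ref{lem:GLP}, so the involution has trace $\pm1$.

All our representations factor through finite quotients. Using Haar measures of mass one, we compute the trace by Lemma~\ref{lem:avg} with $z=\iota$, and by \eqref{eq:trT}:
\begin{align*}
\pm1&=\int_{\hat Q}\overline{\tr(\hat\tau(h)I)}\,\tr(h\sF^\flat\,|\,\hat\sT)\,dh\\
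&=\int_Q\overline{\tr(\kappa\boxtimes\kappa')(h)}\,\tr(h\,|\,\sT)\,dh=\dim\Hom_Q(\kappa\boxtimes\kappa',\sT).
\end{align*}
So the dimension is one both for $Q=K^1$ and for $Q=P$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}
By Lemma~\ref{lem:line}, the eigenspace $\sS_\Omega^{\phi\boxtimes\phi'}$ is $(\kappa\boxtimes\kappa')\otimes\omega_0\otimes\chi$. It remains to show that $\chi$ is trivial on $p'$-elements of $K/K^1$. Such an element lifts to a $p'$-element $z\in C$. By Lemma~\ref{lem:trk} and (W4),
\begin{equation}\label{eq:tr1}
\tr(z\,|\,\sS_\Omega^{\phi\boxtimes\phi'})\in\chi(z)\,\varepsilon_{\sfJ\oplus\sfJ'\oplus\sfW_{00}}(z)\cdot\mathbb{R}_{>0}.
\end{equation}

We compute this trace in a second way. By Lemma~\ref{lem:avg}, it is the average of
\[
(\phi\boxtimes\phi')(h)^{-1}\tr(hz\,|\,\sS_\Omega)
\]
over the centralizer $Z$ of $z$ in $H\times H'$. Write $W=W^z\perp W_z$ with $W_z=(z-1)W$. Since $z$ has order prime to $p$, this decomposition splits $\sB$ and $N$. It is preserved by $Z$, and $w\in W^z$. Hence
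\[
\sS_\Omega=\sS_{\Omega\cap W^z}\otimes\sS_{N\cap W_z},
\]
and $z$ acts trivially on the first factor.

The second factor is the sum of the spaces attached to the cosets of $\sB_0\cap W_z$ in $N\cap W_z$. For $h\in Z$, a coset fixed by $hz$ is fixed by its $p'$-part $z$, and so it is the zero coset. Also $h$ acts trivially on $\sfW$. By (W4), the trace of $hz$ on the second factor is therefore $\varepsilon_\sfW(z)$. Averaging over $Z$ gives
\begin{equation}\label{eq:tr2}
\tr(z\,|\,\sS_\Omega^{\phi\boxtimes\phi'})=\varepsilon_\sfW(z)\cdot\dim\Hom_Z(\phi\boxtimes\phi',\sS_{\Omega\cap W^z}).
\end{equation}
Comparing \eqref{eq:tr1} and \eqref{eq:tr2}, we get $\chi(z)=\varepsilon_{\sfJ\oplus\sfJ'\oplus\sfW_{00}\oplus\sfW}(z)$. The proposition now follows from the next lemma, which is proved in Appendix~\ref{app:sign}. \qed

\begin{lemma}\label{lem:sign}
We have $\varepsilon_{\sfJ\oplus\sfJ'\oplus\sfW_{00}\oplus\sfW}(z)=1$ for every $p'$-element $z\in C$.
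\end{lemma}

\section{Theta correspondences II}

We use the following theorem of Kudla \cite{Ku86}, in the form given in \cite[Chapter~3, IV.4]{MVW}. Let $\pi$ be an irreducible genuine supercuspidal representation of $\tG$, and let $V'$ run through a Witt tower. The full lift of $\pi$ is always zero or irreducible. It is non-zero and supercuspidal for exactly one $V'$, namely the smallest one for which it is non-zero.

Here the covers $\tG$ along the tower are identified as follows. Let $\bH$ be a hyperbolic plane with isotropic line $Y$. Adding $\bH$ to $V'$ tensors $\sS$ with $C_c^\infty(\Hom_D(V,Y))$, and we let $G$ act linearly on this factor. The same theorem holds over finite fields, with the same normalization; see also \cite{AM} and \cite{MQZ}.

\subsection{Proof of Theorem~\ref{thm:main}(i)}\label{sec:proof1}
Put $\lambda=\kappa\otimes\rho$ and $\lambda'=\kappa'\otimes\rho'$. By (M4), the $\sfG_+$-module $\rho_+\otimes\rho'_+$ has a trivial quotient, and $\rho_0\boxtimes\rho'_0$ occurs in $\omega_0$. So Proposition~\ref{prop:key} gives
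\[
\Hom_K(\lambda\boxtimes\lambda',\sS_\Omega)\neq0 .
\]
For $b\in G_{\beta,\sL}$, we have $wb\in\Omega$ if and only if $b$ has trivial image in $\sfG_+$. Hence $K$ is the stabilizer of $\Omega$ in $J\times J'$. The translates of $\sS_\Omega$ belong to distinct cosets of $N$, so their sum is $\ind_K^{J\times J'}\sS_\Omega$. Thus $\lambda\boxtimes\lambda'$ occurs in $\sS$.

By Frobenius reciprocity there is a non-zero map $\pi_\Sigma\boxtimes\pi'_{\Sigma'}\to\sS$. Its source is irreducible and supercuspidal by Proposition~\ref{prop:cover}, so it is a direct summand of $\sS$. Therefore $\theta(\pi_\Sigma)=\pi'_{\Sigma'}$. \qed

\subsection{First occurrence}\label{sec:first}
Let $\pi=\pi_\Sigma$, and fix a Witt tower of $(-\epsilon)$-Hermitian spaces. Form $V'_+$ as in Section~\ref{sec:lift}. Let $V'_\an$ be the anisotropic space such that $V'_+\perp V'_\an$ lies in the tower. It has a unique self-dual lattice function.

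Let $t_1=0$ and $t_2=\half\nu(\varpi_D)$, where $\varpi_D$ is a uniformizer of $D$. Let $\sfL_i$ be the graded piece of $\sL\cap V_0$ in degree $t_i$. It is a formed space over the residue field of $D$. By (SD3) and \cite[\S4.5]{LMS}, we have $\sfG_0=\mathrm{U}(\sfL_1)\times\mathrm{U}(\sfL_2)$.

Let $\bH_i$ be a hyperbolic plane with a self-dual lattice function whose jumps are $t_i+\nu(D^\times)$. For $a=(a_1,a_2)$ put
\[
V'_0=V'_\an\perp\bH_1^{a_1}\perp\bH_2^{a_2},\qquad V'_a=V'_+\perp V'_0 .
\]
The residual space $\sfL'_i$ of $V'_0$ is the sum of an anisotropic space and $a_i$ hyperbolic planes, and
\[
\sfW_{00}=\Hom(\sfL_1,\sfL'_1)\perp\Hom(\sfL_2,\sfL'_2).
\]

Let $\omega_a$ be the splitting over $J$ defined by $V'_a$. Define a quadratic character of $\sfG$ by
\[
\delta_i(g)=\sgn\det(g\,|\,\sL_{t_i}/\sL_{t_i+}).
\]
By (W2), on the factor $C_c^\infty(\Hom_D(V,Y))$ coming from $\bH_i$, the splitting is the linear action twisted by $\delta_i$. So $\omega_a=\omega_{(0,0)}\delta_1^{a_1}\delta_2^{a_2}$. For the same reason, the identification of the covers respects the splittings over pro-$p$ subgroups. After twisting $\rho$ by a character trivial on $p$-elements, we may therefore assume that $\pi=\pi_\Sigma$ with respect to $\omega_{(0,0)}$. Then $\pi=\pi_{\Sigma_a}$ with respect to $\omega_a$, where
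\[
\Sigma_a=(\sL,\beta,\hat\phi,\rho\,\delta_1^{a_1}\delta_2^{a_2}).
\]

Write $\rho_0=\rho_1\boxtimes\rho_2$. By (W2) again, the Weil representations of $\Hom(\sfL_i,\sfL'_i)$ twisted by $\delta_i^{a_i}$ form a tower with the normalization required in Kudla's theorem. So there is a least $a_i$ for which $\rho_i\delta_i^{a_i}$ occurs in the Weil representation, and it is then paired with an irreducible cuspidal representation $\rho'_i$ of $\mathrm{U}(\sfL'_i)$.

This group is not a split $\mathrm{O}_2$. Indeed, if $\sfL_i=0$ then $a_i=0$. If $\sfL_i\ne0$, the Weil representation for a split $\mathrm{O}_2$ is $\bC[\sfL_i]$, which has no cuspidal constituent for $\Sp(\sfL_i)$.

Fix this $a$. Let $\Sigma'$ consist of the triple $(\sL',\beta',\hat\phi')$ of Section~\ref{sec:lift} and the representation $\rho'=\rho'_+\boxtimes\rho'_1\boxtimes\rho'_2$, where $\rho'_+$ is the contragredient of $\rho_+\delta_1^{a_1}\delta_2^{a_2}$. Then $\Sigma'$ is a supercuspidal datum, and $(\Sigma_a,\Sigma')$ satisfies Condition (M). Theorem~\ref{thm:main}(i) and Kudla's theorem give the following.

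\begin{thm}\label{thm:first}
The first occurrence of $\pi$ in the tower is at $V'_a$, which has dimension
\[
\dim V_++\dim V'_\an+2a_1+2a_2 .
\]
There $\theta(\pi)=\pi'_{\Sigma'}$. \qed
\end{thm}

\subsection{Proof of Theorem~\ref{thm:main}(ii) and Corollary~\ref{cor:Mp}}
The cover $\tG$ splits unless $V$ is symplectic and $V'$ is orthogonal of odd dimension \cite{Ku94,MVW}. So at least one of $\tG$ and $\tG'$ splits. Since Condition (M) is symmetric, we may assume that $\tG$ does. Then $\pi$ is of the form $\pi_\Sigma$ by Proposition~\ref{prop:cover}. Apply Theorem~\ref{thm:first} to the tower of $V'$. Since $\pi'$ is supercuspidal, $V'\cong V'_a$ and $\pi'=\pi'_{\Sigma'}$. The pair $(\Sigma_a,\Sigma')$ has the required properties.

A genuine supercuspidal representation of a metaplectic group has a supercuspidal lift in any odd orthogonal tower. So the corollary follows from (ii). \qed

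\medskip
\noindent{\bf Remarks.} 1. If $\beta$ is invertible, then $a=(0,0)$, and no finite theta correspondence is needed. For example, let $E=k(\beta)$ where $\beta^{-2n}$ is a uniformizer of $k$, and let $x\mapsto\bar x$ be the involution of $E$ with $\bar\beta=-\beta$. Let $f\colon E\to k$ be a non-zero linear form with $f(\bar x)=f(x)$, and let $V=E$ with the symplectic form $f(\bar x\beta y)$. Then $\sfG=\{\pm1\}$, and the two resulting representations of $\Sp_{2n}(k)$ are simple supercuspidal. They lift to supercuspidal representations of the orthogonal group of $f(\bar x\beta^2y)$. When $p\mid n$, the field $E$ is wildly ramified and this case lies outside \cite{LMS,LM}.

2. For the epipelagic data $(x,\lambda,\chi)$ of order $m$ in \cite{LMS}, one has $H=J^1=G_{x,1/m}$, $\sfG=\mathsf{S}_\lambda$ and $\sfW=0$. In the exceptional case (E) of that paper, $V_0$ and $V'_0$ are lines. Condition (M4) then requires the character $\rho_0$ of $\sfG_0=\{\pm1\}$ to be trivial. This explains why only half of the characters lift there.

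\appendix

\section{Proof of Lemma~\ref{lem:blocks}}\label{app:blocks}

\subsection{}
For quaternionic $D$, the lattices and characters are obtained by intersection and restriction from an unramified quadratic extension of $k$ which splits $D$ \cite{Sk1}. This is compatible with the decomposition by $r$. So we may assume that $D$ is commutative.

The case $\beta=0$ is clear. Otherwise let $l>0$ be the least level at which the stratum ceases to be semisimple; this is $-k_0(\beta,\Lambda)$ in the notation of \cite{St05}, rescaled. Every $r>0$ with $V_r\neq0$ satisfies $r\ge l$. Choose $\gamma=\bigoplus\gamma_r$, commuting with the projections to the simple summands, which is semisimple at level $l$ and has $\beta-\gamma\in\fa_{-l}$. Then $\gamma_r$ has valuation $-r$ if $r>l$, and $\gamma_r=0$ if $r\le l$. We take $\gamma_r=\beta|_{V_r}$ whenever the latter is still semisimple at level $l$. By \cite[\S3.2]{St05},
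\[
\fh(\beta)=\fb_{0+}+\big(\fh(\gamma)\cap\fa_{l/2+}\big),\qquad \fj(\beta)=\fb_{0+}+\big(\fj(\gamma)\cap\fa_{l/2}\big),
\]
and the same formulas hold on each $V_r$. By induction on the length of the approximating sequence, we may assume the lemma for $\gamma$.

Part (i) follows at once. If $r\ne s$ and $\max(r,s)>l$, the $(r,s)$ block is the same as for $\gamma$. If $\max(r,s)=l$, then $V_r$ and $V_s$ lie in $\ker\gamma$, and the block is cut out by $\fa_{l/2+}$ or $\fa_{l/2}$.

\subsection{}
We prove (ii) for the semisimple characters of each group $\hat H^t=\hat H\cap(1+\fa_{t+})$ with $0\le t<l$. Put $t'=\max(t,l/2)$. By \cite[Definition~3.13]{St05}, a character of $\hat H^t$ is semisimple if and only if two conditions hold:
\begin{enumerate}[(a)]
\item its restriction to each simple summand is a simple character, and its restriction to $\ker\beta$ is trivial;
\item its restriction to $\hat H^{t'}$ is a semisimple character for $\gamma$, multiplied by $1+X\mapsto\psi(\half\Tr(\beta-\gamma)X)$.
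\end{enumerate}
Let $X,Y\in\fh$. By (i), $\sum_{s\neq r}X_{rs}Y_{sr}$ lies in $\fa_{r+}$, and $\hat\phi_r$ is trivial on $1+\fa_{r+}$. So the product formula in (ii) defines a character.

Condition (a) concerns each $V_r$ separately. By induction, and since $\beta-\gamma$ is block diagonal, condition (b) says that the character is given on $\hat H^{t'}$ by the product formula, with factors satisfying (b) on each $V_r$. As $\hat H^t=(1+\fb_{t+})\hat H^{t'}$, this proves (ii). \qed

\section{Sign calculations}\label{app:sign}

We prove Lemma~\ref{lem:sign}. All isomorphisms below are isomorphisms of $\bF_p[z]$-modules. If $z$ preserves a symplectic form on $\sfU$, then $\dim\sfU_z$ is even and $\varepsilon_{\sfU\oplus\sfU}(z)=1$.

\subsection{}
By \eqref{eq:off}, the off-diagonal parts of $\sfJ$ and $\sfJ'$ add up to $\sfW_\off$. So $\sfW_\off$ and $\sfW_{00}$ each occur twice in $\sfJ\oplus\sfJ'\oplus\sfW_{00}\oplus\sfW$, and they contribute nothing. It remains to treat each $V_r$ with $r>0$. From now on we assume that $V=V_r$, and we identify $V'$ with $V$ by $w$. Put
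\[
\sfA=\fa_{r/2}/\fa_{r/2+}\cong\sfW,\qquad \sfE=\fj/\fh,\qquad \alpha=\Ad\beta .
\]
The operators $\alpha$ and $*$ act on $\sfA$ and on $\sfE$. They commute with $z$, and $*\alpha*=\alpha^{-1}$. Write $\sfA=\sfA_1\oplus\sfA_2$ and $\sfE=\sfE_1\oplus\sfE_2$, where $\alpha-1$ is nilpotent on the first summand and invertible on the second. A superscript $\pm$ denotes the $\pm1$-eigenspace of $*$. Then $\sfJ=\sfE^-$. By \eqref{eq:adj}, $\sfJ'$ is the $(-1)$-eigenspace of the involution $\alpha^{-1}*$.

On $\sfE_1$ the operator $\alpha$ has odd order, so $*$ and $\alpha^{-1}*$ are conjugate by a power of $\alpha$. On $\sfE_2$, a vector on which both involutions have the same eigenvalue is fixed by $\alpha$, and so it is zero. Counting dimensions, their $(-1)$-eigenspaces in $\sfE_2$ are complementary. Hence
\begin{equation}\label{eq:JJ}
\sfJ\oplus\sfJ'\cong\sfE_1^-\oplus\sfE_1^-\oplus\sfE_2 .
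\end{equation}
The form in (S2) is invariant under $\alpha$ and under $\iota=-*$. So $\sfE_1^-$ and $\sfE_2$ are symplectic.

\subsection{}
We claim that $\sfA_2\cong\sfE_2$. Let $X\in\fj$ and $g=1+X$. Since $g$ normalizes $\hat\phi$, the formula in (S1) gives $g^{-1}\beta g-\beta\in\fa_{-r/2}$. Hence $(\alpha-1)\fj\subseteq\fa_{r/2}$.

Now let $X\in\fh$ and $Y\in\fa_{r/2}\subseteq\fj$. The commutator $[g,1+Y]$ is congruent to $1+gYg^{-1}-Y$ modulo $\fa_{r+}$, and $\hat\phi$ is trivial on it. So $\psi(\half\Tr(g^{-1}\beta g-\beta)Y)=1$ for all such $Y$. This gives $(\alpha-1)\fh\subseteq\fa_{r/2+}$.

Thus $\alpha-1$ kills the kernel and the cokernel of the natural map $\sfA\to\sfE$, which proves the claim. Together with \eqref{eq:JJ}, it gives
\[
\varepsilon_{\sfJ\oplus\sfJ'\oplus\sfW}(z)=\varepsilon_{\sfA_1}(z).
\]

\subsection{}
The pairing $\psi(\Tr X\beta Y)$ on $\sfA$ is perfect and $\alpha$-invariant, so it is perfect on $\sfA_1$. Since $1+\alpha$ is invertible on $\sfA_1$, the pairing $\psi(\Tr\beta(XY+YX))$ is also perfect there. It is $z$-invariant, and $\sfA_1^+$ and $\sfA_1^-$ are isotropic for it because $\beta^*=-\beta$. By \eqref{eq:hyp},
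\[
\varepsilon_{\sfA_1}(z)=\sgn\det(z\,|\,\sfA_1^-).
\]
We show that this determinant is trivial on $\sfG$.

Regard $\sfG$ as the group of $\bF_p$-points of the unitary group of the $\bF_p$-algebra $\fb_0/\fb_{0+}$ with its involution. This algebraic group acts on the bimodule $\sfA$ by conjugation, and it commutes with $\alpha$ and $*$. So $\det(\cdot\,|\,\sfA_1^-)$ is an algebraic character defined over $\bF_p$. By (SD3), the identity component is a product of restrictions of scalars of unitary, symplectic and special orthogonal groups, none of which is a split $\mathrm{SO}_2$. Hence the character is trivial on $\sfG^\circ$.

The group $\sfG$ is generated by $\sfG^\circ$ and the reflections in its orthogonal factors. A reflection lifts to an element $z\in G_{\beta,\sL}$ of order two. Let $V=V^+\perp V^-$ be the eigenspace decomposition of $z$. The $(-1)$-eigenspace of $z$ on $\sfA_1^-$ is isomorphic to the block of $\sfA_1$ coming from $\Hom_D(V^+,V^-)$. On this block $\psi(\Tr X^*\beta Y)$ is a non-degenerate alternating form. So its dimension is even, and $\det(z\,|\,\sfA_1^-)=1$. This proves Lemma~\ref{lem:sign}. \qed

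\end{document}
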